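\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks=true,urlcolor=blue,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem*{mainagain}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Projective surfaces admit Stein trisections}
\author{Claude}
\date{Autonomous unpublished manuscript}

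\begin{abstract}
We show that a compact complex surface has a trisection whose three sectors are analytic polyhedra if and only if it is projective. The existence statement answers a question of Lambert-Cole and Meier. It rests on the fact, also proved here, that every algebraic curve in $\CP^2$, however singular, already lies in bridge position with respect to some genus one Stein trisection.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Gay and Kirby showed that every closed, oriented, smooth $4$--manifold can be cut into three $1$--handlebodies that meet in pairs along $3$--dimensional handlebodies and all together along a surface~\cite{GK}. When the manifold carries a geometric structure, one would like the pieces of such a trisection to be natural objects of that geometry. This paper concerns complex structures. The model is the standard trisection of $\CP^2$, whose sectors are the unit bidisks in the three affine charts. More generally, a \emph{Stein trisection} of a complex surface is a trisection whose sectors are analytic polyhedra.

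Stein trisections were introduced by Lambert-Cole and Meier, who asked whether every projective surface has one~\cite[Question~1.15]{LM}. Their definition used open covers. The polyhedral definition is due to Lambert-Cole, who constructed infinitely many examples on the $4$--ball in connection with the Schoenflies problem~\cite{LC}. Zupan gave a partial answer to the question by finding Stein trisections of two explicit hypersurfaces of each degree in $\CP^3$~\cite{Zupan}. To our knowledge, no other closed examples were known. The symplectic counterpart was settled by Lambert-Cole, Meier and Starkston, who constructed Weinstein trisections of symplectic $4$--manifolds~\cite{LMS}.

We answer the question in full, and we also prove the converse.

\begin{theorem}
\label{thm:main}
A compact complex surface admits a Stein trisection if and only if it is projective.
\end{theorem}

The existence statement holds for both definitions (see Proposition~\ref{prop:open}). More precisely, any finite holomorphic map $X\to\CP^2$ pulls back the standard trisection to a trisection of $X$ once it has been composed with a suitable endomorphism of $\CP^2$.

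The construction follows the strategy of~\cite{LMS}. There, the $4$--manifold is presented as a branched cover of $\CP^2$, and the branch curve is isotoped into bridge position. This is done by moving its special points over the equator of a pencil of lines and then stretching the lines until those points enter the third sector. A complex curve is too rigid for this treatment, and this was the obstacle identified in~\cite{LM}. We therefore leave the curve in place and move the trisection. The equator becomes a Jordan curve through the special values, and the stretching function becomes a logarithmic potential. Pseudoconvexity forces this potential to be subharmonic, but a subharmonic function can have deep, narrow wells, and these are just what the argument of~\cite{LMS} needs. The outcome is a holomorphic version of their bridge position theorem in which the curve is not isotoped at all.

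\begin{theorem}
\label{thm:curves}
For every reduced algebraic curve $C\subset\CP^2$ there is a finite holomorphic map $G\colon\CP^2\to\CP^2$ that pulls back the standard trisection to a genus one Stein trisection with respect to which $C$ is in bridge position.
\end{theorem}

Definitions are collected in Section~\ref{sec:defs}. In Section~\ref{sec:pullback} we recall how trisections lift to branched covers, and in Section~\ref{sec:bridge} we prove Theorem~\ref{thm:curves} and the existence statement. The converse has two steps. In Section~\ref{sec:levi} we show that a Stein trisection determines three singular holomorphic foliations of the whole surface. In Section~\ref{sec:projective} we use the curvature of the web that they form to prove projectivity. Section~\ref{sec:examples} contains examples.

\section{Definitions, two notions of Stein trisection, and open questions}
\label{sec:defs}

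Throughout, complex surfaces are smooth and connected, and the indices $\lambda,\mu$ lie in $\Z_3$. Corners are rounded whenever we speak of the diffeomorphism type or the isotopy class of a domain.

A \emph{trisection} $\TT$ of a closed $4$--manifold $X$ is a decomposition $X=Z_1\cup Z_2\cup Z_3$ with the following properties.
\begin{enumerate}
\item The \emph{sector} $Z_\lambda$ is a $1$--handlebody $\natural^{k_\lambda}(S^1\times B^3)$.
\item The \emph{wall} $H_\lambda=Z_{\lambda-1}\cap Z_\lambda$ is a smoothly embedded $3$--dimensional handlebody, and $\partial Z_\lambda=H_\lambda\cup H_{\lambda+1}$.
\item The \emph{core} $\Sigma=Z_1\cap Z_2\cap Z_3$ is the boundary of each wall.
\end{enumerate}
The core is connected, and its genus $g$ is the \emph{genus} of $\TT$. One has $\chi(X)=2+g-k_1-k_2-k_3$. As usual, each sector has a corner along the core. That is, near each point of $\Sigma$ there are smooth functions $s_1,s_2,s_3$, with $(s_1-s_2,s_2-s_3)$ a submersion, such that
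\begin{equation}
\label{eq:model}
Z_\lambda=\{s_\lambda=\max(s_1,s_2,s_3)\}.
\end{equation}

An \emph{analytic polyhedron} in a complex surface is a compact set of the form
$$\{x\in\Omega : |h(x)|\le 1 \text{ for all } h\in\mathcal H\},$$
where $\Omega$ is a Stein open set and $\mathcal H$ is a finite set of holomorphic functions on $\Omega$.

\begin{definition}[\cite{LC,Zupan}]
A trisection of a compact complex surface is a \emph{Stein trisection} if each sector is an analytic polyhedron.
\end{definition}

\begin{example}
The \emph{standard trisection} $\TT_0$ of $\CP^2$ has sectors
$$Z_\lambda=\{[z_1:z_2:z_3] : |z_\lambda|=\max(|z_1|,|z_2|,|z_3|)\}.$$
It is a Stein trisection of genus one, and \eqref{eq:model} holds with $s_\lambda=\log|z_\lambda|$.
\end{example}

A map $F$ is \emph{transverse} to a trisection $\TT$ of its target if it is transverse to the walls and to the core. We then write $F^*\TT$ for the decomposition into the preimages of the sectors. It satisfies \eqref{eq:model}, although its pieces need not be handlebodies.

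The original definition in~\cite{LM} asks instead for a cover of $X$ by three Stein open sets. These must be open $1$--handlebodies, their double intersections must be open $1$--handlebodies of genus $g$, and their triple intersection must be the product of a genus $g$ surface and an open disk. We call such a cover an \emph{open Stein trisection}. Our construction yields both kinds at once.

\begin{proposition}
\label{prop:open}
Let $F\colon X\to\CP^2$ be a finite holomorphic map that is transverse to $\TT_0$. If $F^*\TT_0$ is a trisection, then it is a Stein trisection, and its sectors have neighborhoods that form an open Stein trisection.
\end{proposition}

\begin{proof}
The preimage of a Stein manifold under a finite map is Stein. So $F^{-1}(\{z_\lambda\ne0\})$ is Stein, and the functions $(z_\mu/z_\lambda)\circ F$ cut out a sector in it. For the same reason the sets
$$F^{-1}(\{|z_\mu|<e^\eps|z_\lambda| \text{ for } \mu\ne\lambda\})$$
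are Stein. For small $\eps>0$, transversality shows that each of them is a sector with an open collar added. The double intersections fiber over $(-\eps,\eps)$ by $\log|z_{\lambda-1}/z_\lambda|$, with fiber a wall with an open collar added. The triple intersection fibers over an open hexagon by $(\log|z_1/z_3|,\log|z_2/z_3|)$, with fiber the core.
\end{proof}

The ``only if'' part of Theorem~\ref{thm:main} concerns the polyhedral definition only.

Zupan's examples have the smallest possible genus, whereas ours usually have very large genus (see Section~\ref{sec:examples}). This leaves two natural questions.

\begin{question}
Does every projective surface have a Stein trisection that realizes its trisection genus?
\end{question}

\begin{question}
Does every trisection of a projective surface become isotopic to a Stein trisection after stabilization?
\end{question}

\section{Finite maps pull back trisections}
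\label{sec:pullback}

Bridge position was defined for smooth surfaces by Meier and Zupan~\cite{MZ} and for certain singular surfaces in~\cite{LMS}. We use a version that allows all singularities of complex curves.

Let $C$ be a reduced compact curve in a compact complex surface $Y$. A submanifold is \emph{transverse} to $C$ if it misses the singular points and is transverse to the smooth part. A \emph{Milnor ball} is a sufficiently small round ball, in holomorphic coordinates, about a point of $C$. The point may be smooth or singular.

A \emph{half-ball} in a sector $Z$ is a $4$--ball $Q\subset Z$ whose boundary is the union of the $3$--ball $Q\cap\partial Z$ and a properly embedded $3$--ball, called the \emph{frontier} of $Q$. We call $Q$ \emph{conical} if its frontier misses $C$ and $Q$ is isotopic to a Milnor ball through domains whose boundaries are transverse to $C$.

\begin{definition}
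\label{def:bridge}
The curve $C$ is in \emph{bridge position} with respect to a trisection of $Y$ if
\begin{enumerate}
\item the walls and the core are transverse to $C$;
\item each $C\cap H_\lambda$ is a trivial tangle, that is, a collection of simultaneously boundary-parallel arcs; and
\item each $C\cap Z_\lambda$ is contained in a disjoint union of conical half-balls.
\end{enumerate}
\end{definition}

Condition (3) holds in particular if $(Z_\lambda,C\cap Z_\lambda)\cong D^2\times(D^2,\mathbf y)$ for a finite set $\mathbf y$. In that case one takes the products of $D^2$ with disjoint half-disks about the points of $\mathbf y$. By transversality and isotopy extension, bridge position persists under $C^\infty$--small perturbations of the trisection.

We will verify conditions (2) and (3) with the following standard device.

\begin{lemma}
\label{lem:shrink}
Let $V$ and $V'\subset\Int V$ be compact domains with corners in a manifold, and let $K$ be a closed subset that is a submanifold near $W=V\setminus\Int V'$. Suppose that a vector field defined near $W$ is tangent to $K$, points strictly out of $V$ and out of $V'$ along all of their faces, and has no complete trajectory in $W$. Then $V$ is isotopic to $V'$ through domains whose boundaries are transverse to $K$, and $(V,K\cap V)\cong(V',K\cap V')$.
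\end{lemma}

\begin{proof}
Round the corners so that the field stays transverse to both boundaries. No half-trajectory remains in $W$, since its limit set would contain a complete trajectory. Hence every trajectory runs from $\partial V'$ to $\partial V$, and the flow identifies $(W,K\cap W)$ with $(\partial V',K\cap\partial V')\times[0,1]$.
\end{proof}

The next theorem and its proof are due to Lambert-Cole, Meier and Starkston~\cite[Theorem~4.1]{LMS}. We recall the argument because our singularities are more general than theirs.

\begin{theorem}
\label{thm:pullback}
Let $f\colon X\to Y$ be a finite holomorphic map of compact complex surfaces that is unbranched outside $C$. If $C$ is in bridge position with respect to a trisection $\TT$ of $Y$, then $f$ is transverse to $\TT$ and $f^*\TT$ is a trisection of $X$.
\end{theorem}

\begin{proof}
Over a smooth point of $C$, the map has the local form $(x,y)\mapsto(x,y^e)$ with $C=\{y=0\}$. So $f$ is transverse to every submanifold that is transverse to $C$.

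A trivial tangle has the form $(S,\mathbf y)\times[0,1]$, where $S$ is a surface with boundary. Its branched covers are again products, so $f^{-1}(H_\lambda)$ is a disjoint union of handlebodies.

Let $Q$ be one of the conical half-balls in $Z_\lambda$. By transversality, $f^{-1}(Q)$ is diffeomorphic to the preimage of a Milnor ball. Each component of the latter is a small sublevel set of a non-negative real-analytic function with an isolated zero. By the curve selection lemma, the gradient of such a function never points opposite to the radial direction near the zero, so the sublevel set is a $4$--ball (cf.~\cite[Section~3]{Milnor}). Removing the half-balls from $Z_\lambda$ leaves a $1$--handlebody over which $f$ is unbranched, and its preimage is a disjoint union of $1$--handlebodies. The $4$--balls are attached to this preimage along the lifts of the frontiers, which are disjoint $3$--balls. Hence $f^{-1}(Z_\lambda)$ is a disjoint union of $1$--handlebodies.

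All of these handlebodies have connected boundary. So each component of each lifted wall or sector contains exactly one component of $f^{-1}(\Sigma)$. Since $X$ is connected, all the pieces are connected.
\end{proof}

\section{Putting plane curves in bridge position}
\label{sec:bridge}

Fix a reduced curve $C\subset\CP^2$ of degree $b\ge1$. The proof of Theorem~\ref{thm:curves} has four steps.
\begin{enumerate}
\item We draw a Jordan curve $\gamma$ through the special values of a pencil of lines, and we associate a trisection $\TT(u)$ with each suitable potential $u$ for $\gamma$.
\item In Lemma~\ref{lem:wells} we find a potential with a well at each special value.
\item In Proposition~\ref{prop:bridge} we show that $C$ is in bridge position with respect to $\TT(u)$. The resulting picture is the one in~\cite[Section~5]{LMS}.
\item In Lemma~\ref{lem:poly} we approximate $\TT(u)$ by pullbacks of $\TT_0$.
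\end{enumerate}

Linear changes of coordinates can be absorbed into $G$, so we may assume that $[0:0:1]\notin C$. Let $\pi([z_1:z_2:z_3])=[z_1:z_2]$. In the affine coordinates $z=z_2/z_1$ and $w=z_3/z_1$ we have $\pi(z,w)=z$. Choose distinct points $v_1,\dots,v_m\in\CP^1$, with $m\ge2$, outside of which $\pi|_C$ is a $b$--sheeted covering map. After a M\"obius transformation, the $v_j$ lie in $\C^*$ and have distinct arguments. After adding a generic constant to $w$, the points $(v_j,w_{jk})$ of $C$ over any given $v_j$ have nonzero $w$--coordinates with distinct arguments. Fix $\alpha\in(0,\pi)$ so small that, for each $j$, the angular intervals $|\arg(w/w_{jk})|\le\alpha$ are disjoint.

By interpolation, there is a real trigonometric polynomial $T$ such that the real-analytic Jordan curve $\gamma=\{e^{T(\vartheta)+i\vartheta}\}$ passes through every $v_j$. It divides $\CP^1$ into closed disks $D_1\ni0$ and $D_2\ni\infty$. Near each $v_j$ choose a holomorphic coordinate $\zeta$, centered at $v_j$, in which $D_1=\{\im\zeta\ge0\}$. Put $\rho=|\zeta|$.

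\begin{definition}
A \emph{potential} for $\gamma$ is a function $u\colon\C\to\R$ such that
\begin{enumerate}
\item the restrictions of $u$ to $D_1$ and $D_2\setminus\{\infty\}$ extend across $\gamma$ to harmonic functions $u_1$ and $u_2$;
\item $u_2-\log|z|$ extends harmonically over $\infty$; and
\item along $\gamma$, the normal derivative of $u_2-u_1$ toward $D_2$ is positive.
\end{enumerate}
\end{definition}

Near $\gamma$ we have $u=\max(u_1,u_2)$, so $u$ is subharmonic. Let $\TT(u)$ be the decomposition of $\CP^2$ into the closures of the sets
$$Z_\lambda=\{z\in D_\lambda,\ \log|w|\le u(z)\}\quad(\lambda=1,2),\qquad Z_3=\{\log|w|\ge u(z)\}.$$
The first two are disk bundles over disks, and $Z_3$ is star-shaped about $[0:0:1]$. The wall $H_2$ is a disk bundle over $\gamma$, while $H_1$ and $H_3$ are circle bundles over $D_1$ and $D_2$. The local model \eqref{eq:model} is given by $(u_1,u_2,\log|w|)$. So $\TT(u)$ is a trisection of genus one. By (2), the function $u-\log|w|$ also makes sense over $z=\infty$.

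\begin{lemma}
\label{lem:wells}
There are radii $0<r<R$ and a potential $u$ such that the disks $U_j=\{\rho\le R\}$ about the $v_j$ are disjoint and the following hold, where $V_j=\{\rho\le r\}\subset U_j$.
\begin{enumerate}
\item[(W0)] Over $U_j$, the curve $C$ lies in the union of the sets $\{|\log(w/w_{jk})|<\alpha\}$.
\item[(W1)] Over the complement of $\bigcup_j\Int U_j$, we have $u-\log|w|>0$ on $C$.
\item[(W2)] Over $V_j$, we have $u-\log|w|<0$ on $C$.
\item[(W3)] On every sheet of $C$ over a half-annulus $D_\lambda\cap\{r\le\rho\le R\}$, we have $\partial_\rho(u_\lambda-\log|w|)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first treat the singular function
$$u_0=c+\frac1m\sum_j\log|z-v_j|.$$
Every branch of $C$ at $(v_j,w_{jk})$ has a parametrization $\zeta=s^e$, $w=w(s)$, with $w(0)\ne0$. Hence $\rho\,\partial_\rho\log|w|\to0$ along $C$ as $\rho\to0$, whereas $\rho\,\partial_\rho u_0\to1/m$. Choose $R$ so small that (W0) holds and $\partial_\rho(u_0-\log|w|)>0$ on $C$ for $0<\rho\le R$. This choice does not depend on $c$. Since $C$ is compact and misses $[0:0:1]$, we can next choose $c$ so large that $u_0$ satisfies (W1). Finally, choose $r$ so small that the maximum of $u_0$ on $\partial V_j$ is less than the minimum of $\log|w|$ on $C\cap\pi^{-1}(U_j)$.

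We now move the point masses into $D_2$ and sweep them back onto $\gamma$. Let $\varphi$ be a conformal map from $D_2$ to the closed unit disk. It extends conformally across $\gamma$, because $\gamma$ is real-analytic. For points $v_j'\in\Int D_2$ close to the $v_j$, set
$$\beta_j=\frac{\varphi-\varphi(v_j')}{1-\overline{\varphi(v_j')}\,\varphi},\qquad
u_1=c+\frac1m\sum_j\log|z-v_j'|,\qquad
u_2=u_1-\frac1m\sum_j\log|\beta_j|.$$
The logarithmic poles at $v_j'$ cancel in $u_2$. Each $-\log|\beta_j|$ vanishes on $\gamma$ and has positive normal derivative toward $D_2$. So $u_1$ and $u_2$ define a potential $u$.

As $v_j'\to v_j$, the function $\beta_j$ converges to a constant of modulus one, locally uniformly away from $v_j$. Thus $u_\lambda-u_0\to0$, with all derivatives, on $D_\lambda\setminus\bigcup_j\Int V_j$. This gives (W1) and (W3) when the $v_j'$ are close enough to the $v_j$. It also gives (W2), since the subharmonic function $u$ is bounded on $V_j$ by its maximum on $\partial V_j$.
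\end{proof}

\begin{proposition}
\label{prop:bridge}
With $u$ as in Lemma~\ref{lem:wells}, the curve $C$ is in bridge position with respect to $\TT(u)$.
\end{proposition}

\begin{proof}
By (W2), all points of $C$ over the $V_j$ lie in $\Int Z_3$. Elsewhere $C$ is locally a graph over $\CP^1$, so it is transverse to $H_2$. By (W1) and (W2), it meets $H_1\cup H_3$ only over the annuli $\{r<\rho<R\}$. There, (W3) shows that it is transverse to $H_1$ and $H_3$. It is also transverse to $\Sigma$, because $\partial_\rho$ is tangent to $\gamma$.

Several of the remaining steps apply Lemma~\ref{lem:shrink} to a lift, under $\pi$, of a vector field on the base. The requirements on the lift are convex, so it suffices to meet them near each point and use a partition of unity. Away from $C$, the vertical component is at our disposal. On $C$ it is dictated by tangency, and there we use (W3).

\smallskip
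\emph{The sectors $Z_1$ and $Z_2$.} On $U_j\cap D_1$, consider the vector field $\dot\zeta=-(\zeta+i\delta)$, where $\delta>0$. It points out of $D_1$ along $\gamma$. For small $\delta$ it points into $U_j$ along $\partial U_j$, and by (W3) it strictly decreases $u_1-\log|w|$ on each sheet of $C$ over the half-annulus. The rest of $D_1$ is a disk. So the field extends to all of $D_1$, pointing outward along $\gamma$, in such a way that every backward trajectory converges to a radial source $z_0\notin\bigcup_jU_j$.

Choose $M<e^{u(z_0)}$ larger than $|w|$ at every point of $C$ over $z_0$. Lift the field to a neighborhood of $Z_1$ so that it is tangent to $C$, points out of $Z_1$ along $H_1$, and is the radial field in $w$ on $\{z=z_0,\ |w|\ge M\}$. The first two requirements are compatible along $C\cap H_1$ by the choice of $\delta$. For small $\eps$, the lift points out of the bidisk $\{|z-z_0|\le\eps,\ |w|\le M\}$. A complete trajectory in $Z_1$ must lie over $z_0$, so it meets the interior of this bidisk. By Lemma~\ref{lem:shrink}, we may replace $Z_1$ by the bidisk, in which $C$ consists of $b$ disjoint graphs. Hence
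$$(Z_1,C\cap Z_1)\cong D^2\times(D^2,\ b\text{ points}).$$
The same argument applies to $Z_2$, with $\delta<0$ and $z_0\ne\infty$.

\smallskip
\emph{The sector $Z_3$.} For each point $(v_j,w_{jk})$, put $y=\log(w/w_{jk})$ and
$$Q_{jk}=\{z\in U_j,\ |\im y|\le\alpha,\ u(z)-\log|w_{jk}|\le\re y\le K\},$$
where $K$ is a large constant. These are disjoint half-balls in $Z_3$. By (W0) and (W1), they contain $C\cap Z_3$ and their frontiers miss $C$. By (W2), the point $(\zeta,y)=(0,0)$ is interior to $Q_{jk}$. Let $Q'$ be a Milnor ball about this point in the coordinates $(\zeta,y)$.

Near $Q_{jk}\setminus\Int Q'$, we seek a lift of $\rho\,\partial_\rho$ that is tangent to $C$, points out of both domains, and is the radial field in $y$ on the fiber $\{\zeta=0\}$. Near that fiber, and near points of $\partial Q'\setminus C$, the radial field in $(\zeta,y)$ will do. Along $C\cap\partial Q_{jk}$, the tangent lift points outward by (W3). Along $C\cap\partial Q'$, it points outward because on a branch $\zeta=s^e$, $y=y(s)$ it is radial in $s$, and $|\zeta|^2+|y|^2$ has positive radial derivative for small $s\ne0$. So the lift exists. It has no complete trajectory in $Q_{jk}\setminus\Int Q'$, since $\rho$ grows exponentially off the fiber $\{\zeta=0\}$ and $|y|$ grows exponentially on it. By Lemma~\ref{lem:shrink}, $Q_{jk}$ is conical.

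\smallskip
\emph{The wall $H_2$.} The meridian disks over $v_1,\dots,v_m$ miss $C$ and cut $H_2$ into $m$ balls, each lying over an arc of $\gamma$. On such an arc, take a vector field that points away from a source $z_0\notin\bigcup_jU_j$. It decreases $\rho$ near both ends. Lifting it as we did for $Z_1$, we find that the ball and its tangle are diffeomorphic to $[0,1]\times(D^2,\ b\text{ points})$. Shadow arcs for this trivial tangle can be isotoped off the two meridian disks, so $C\cap H_2$ is trivial.

\smallskip
\emph{The walls $H_1$ and $H_3$.} The part of $H_1$ over $U_j$ is $(U_j\cap D_1)\times S^1$, with $\arg w$ as the second coordinate. The part over the half-annulus is $A\times[0,\pi]$, where $A=[r,R]\times S^1$ and the last coordinate is $\arg\zeta$. By (W1)--(W3), each sheet of $C$ meets $H_1$ exactly once, and transversally, over each radial segment. So $C$ meets $A\times[0,\pi]$ in a braid with $b$ strands. Both ends $A\times\{0,\pi\}$ lie in $\partial H_1$. We can therefore straighten the braid by a diffeomorphism of $H_1$ that preserves each $A\times\{\vartheta\}$ and is the identity elsewhere. The strands become semicircles in distinct half-disks $(U_j\cap D_1)\times\{\mathrm{pt}\}$, and they cut off disjoint bridge disks. Thus $C\cap H_1$ is trivial, and the same holds for $C\cap H_3$.
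\end{proof}

It remains to make the sectors into analytic polyhedra. The following is a smooth variant of the lemniscate theorem of Bloom, Levenberg and Lyubarskii~\cite{BLL}, who approximate circled sets in $\C^2$ using two homogeneous polynomials.

\begin{lemma}
\label{lem:poly}
For every potential $u$ there are finite holomorphic maps $G_d\colon\CP^2\to\CP^2$, defined for large $d$ and transverse to $\TT_0$, such that the $G_d^*\TT_0$ are genus one trisections whose walls converge in $C^\infty$ to those of $\TT(u)$.
\end{lemma}

\begin{proof}
The function $\tau=u_2-u_1$ is a submersion near $\gamma$. For small $\eps$, let $N_\eps$ be the annulus $\{|\tau|\le\eps\}$ about $\gamma$. Consider the function that equals $u_1$ on $D_1\cup N_{2\eps}$ and $u_2-2\eps$ elsewhere. It is subharmonic, it is harmonic off the curve $\{\tau=2\eps\}$, and it is $\log|z|+O(1)$ at infinity. By the Riesz decomposition and Liouville's theorem, it equals a constant plus $\int\log|z-a|\,d\nu(a)$ for a probability measure $\nu$ on that curve.

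Approximate $\nu$ weakly by averages of $d$ point masses. This gives polynomials $A_d$ of degree $d$, with all zeros on $\{\tau=2\eps\}$, such that $\frac1d\log|A_d|-u_1\to0$ in $C^\infty$ on $D_1\cup N_\eps$. In the same way we obtain polynomials $B_d$ of degree $d$, with all zeros on $\{\tau=-2\eps\}$, such that $\frac1d\log|B_d|-u_2\to0$ in $C^\infty$ on $D_2\cup N_\eps$, including at $\infty$.

For large $d$, the equation $|A_d|=|B_d|$ cuts out a single curve $\gamma_d$ in $N_\eps$. It does so transversally, and $\gamma_d\to\gamma$. The maximum principle gives $|B_d/A_d|<1$ on $D_1\setminus N_\eps$ and $|A_d/B_d|<1$ on $D_2\setminus N_\eps$. Hence $u^d=\frac1d\log\max(|A_d|,|B_d|)$ is a potential for $\gamma_d$. The homogenizations of $A_d$ and $B_d$ have no common zero on $\CP^1$, so
$$G_d=[A_d(z_1,z_2):B_d(z_1,z_2):z_3^d]$$
is a finite holomorphic map. It is transverse to $\TT_0$, and $G_d^*\TT_0=\TT(u^d)$.
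\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
Take $u$ from Lemma~\ref{lem:wells} and $G=G_d$ from Lemma~\ref{lem:poly}. For large $d$, Proposition~\ref{prop:bridge} and the persistence of bridge position show that $C$ is in bridge position with respect to $G^*\TT_0$. This trisection is Stein by Proposition~\ref{prop:open}.
\end{proof}

\begin{theorem}
\label{thm:exist}
Let $X$ be a compact complex surface and $f\colon X\to\CP^2$ a finite holomorphic map. There is a finite holomorphic map $G\colon\CP^2\to\CP^2$ such that $G\circ f$ is transverse to $\TT_0$ and $(G\circ f)^*\TT_0$ is a Stein trisection of $X$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:curves} to a reduced curve containing the branch locus of $f$. By Theorem~\ref{thm:pullback}, $f$ is transverse to $G^*\TT_0$ and $f^*G^*\TT_0$ is a trisection. It is Stein by Proposition~\ref{prop:open}.
\end{proof}

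\section{Extending the Levi foliations}
\label{sec:levi}

In this section and the next, $X$ is an arbitrary compact complex surface with a Stein trisection. A sector may be defined by many functions, and no compatibility between the functions of different sectors is assumed. We first show that a single function accounts for an entire wall.

\begin{lemma}
\label{lem:walls}
Let $H$ be a wall of a sector $Z$. There is a holomorphic function $h$ near $Z$ such that $|h|=1$ and $dh\ne0$ at every point of $H$. Moreover, $\Sigma$ is real-analytic and contains no germ of a complex curve.
\end{lemma}

\begin{proof}
Let $Z$ be defined by $\Omega$ and $\mathcal H$. We may assume that $\Omega$ is connected and that no member of $\mathcal H$ is constant. Write $H^\circ=H\setminus\Sigma$.

If $h\in\mathcal H$ and $|h(q)|=1$ at a point $q\in H^\circ$, then $dh(q)\ne0$, by the Hopf lemma applied to $\log|h|$ on $Z$. So $\{|h|=1\}$ is a smooth real-analytic hypersurface near $q$. Let $W_h$ be the closure in $H^\circ$ of the interior of $H^\circ\cap\{|h|=1\}$. The finitely many closed sets $\{|h|=1\}$ cover $H^\circ$, and hence so do the $W_h$. At a point $q\in W_h$, the hypersurface $\{|h|=1\}$ has contact of infinite order with $H$. Therefore these hypersurfaces coincide near $q$ for all $h$ with $q\in W_h$, and they contain a neighborhood of $q$ in $H$. Thus each $W_h$ is open and closed. It follows that $|h|=1$ on all of $H$ for some $h\in\mathcal H$, and that $H^\circ$ is real-analytic.

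Now let $q\in\Sigma$. Choose holomorphic coordinates $(x,y)$ centered at $q$ with $T_qH=\{\im x=0\}$. Near $q$, the complex tangent lines of $H$ are spanned by $\partial_y+s\,\partial_x$ for a smooth function $s$ on $H$, and $\partial_yh+s\,\partial_xh=0$ on $H$. The ring of complex Taylor series on $H$ at $q$ is $\C[[x,y,\bar y]]$. Taking Taylor series and setting $\bar y=0$, we see that $\partial_xh$ divides $\partial_yh$ in $\C[[x,y]]$, and hence in $\C\{x,y\}$. So $h$ is annihilated by a non-vanishing holomorphic vector field near $q$. Consequently
$$-i\log\bigl(h/h(q)\bigr)=\xi^e$$
for an integer $e\ge1$ and a holomorphic submersion $\xi$ with $\xi(q)=0$.

The set $\{|h|=1\}$ is thus the preimage under $\xi$ of $e$ real lines. Since $H^\circ$ is real-analytic and connected near $q$, it lies in the preimage of one of them. After multiplying $\xi$ by a constant, $H\subset\{\im\xi=0\}$. Likewise, the other wall of $Z$ lies in $\{\im\xi'=0\}$ for a holomorphic submersion $\xi'$ with $\xi'(q)=0$. These two hypersurfaces are transverse by \eqref{eq:model}. After a choice of signs, near $q$ we have
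$$Z=\{\im\xi\ge0,\ \im\xi'\ge0\},\qquad \Sigma=\{\im\xi=\im\xi'=0\}.$$

In particular, $\Sigma$ is real-analytic. If it contained a germ of a complex curve, then all of its tangent planes would be complex, by analytic continuation. It would then be a compact complex curve in the Stein manifold $\Omega$, which is impossible. So $\xi'$ is non-constant on the curve $\{\xi=0\}$, and by the open mapping theorem this curve meets $H^\circ$. Since $dh\ne0$ on $H^\circ$, we conclude that $e=1$ and $dh(q)\ne0$.
\end{proof}

Let $h_\lambda$ be the function given by Lemma~\ref{lem:walls} for the wall $H_\lambda$ of $Z_\lambda$, and put $\theta_\lambda=-i\log h_\lambda$. This is a multivalued holomorphic submersion near $H_\lambda$ that is real on $H_\lambda$. For $\lambda\ne\mu$, the equations $\im\theta_\lambda=\im\theta_\mu=0$ cut out $\Sigma$ transversally in a neighborhood of $\Sigma$. Let $\Sigma^*\subset\Sigma$ be the set of points whose tangent plane is not a complex line.

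\begin{lemma}
\label{lem:core}
Let $\lambda\ne\mu$. The set $\Sigma\setminus\Sigma^*$ is finite, and it is the intersection of $\Sigma$ with the zero set of the holomorphic form $d\theta_\lambda\wedge d\theta_\mu$. On $\Sigma^*$, the functions $(\theta_\lambda,\theta_\mu)$ are local real coordinates. The classes $[d\theta_\lambda]$ and $[d\theta_\mu]$ in $H^1(\Sigma;\R)$ are linearly independent.
\end{lemma}

\begin{proof}
Put $\Theta=(\theta_\lambda,\theta_\mu)$. For $q\in\Sigma$ we have $T_q\Sigma=d\Theta_q^{-1}(\R^2)$. If $d\Theta_q$ is invertible, then $q\in\Sigma^*$ and $\Theta$ gives coordinates on $\Sigma$ near $q$. Otherwise $\ker d\Theta_q$ is a nonzero complex subspace of $T_q\Sigma$, so it equals $T_q\Sigma$.

The set $\Sigma\setminus\Sigma^*$ is compact and real-analytic. If it were infinite, it would contain an arc, and $\Theta$ would be constant on that arc. The corresponding fiber of $\Theta$ would contain a germ of a complex curve lying in $\Sigma$, contrary to Lemma~\ref{lem:walls}. Hence $\Sigma\setminus\Sigma^*$ is finite and $\Sigma^*$ is connected. The form $d\theta_\lambda\wedge d\theta_\mu$ therefore has constant sign on $\Sigma^*$, so its integral over $\Sigma$ is nonzero.
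\end{proof}

By a \emph{foliation} we mean a singular holomorphic foliation. Locally, this is a nonzero meromorphic $1$--form, taken up to a meromorphic factor. The idea of extending a Levi foliation across a Stein region goes back to Lins Neto~\cite{LinsNeto}. We use the Hartogs theorem in the following form (see~\cite{MP}): if $K$ is a compact subset of a Stein surface $\Omega$ and $\Omega\setminus K$ is connected, then every meromorphic function on $\Omega\setminus K$ extends meromorphically to $\Omega$.

\begin{proposition}
\label{prop:foliations}
There are three distinct foliations $\cF_1,\cF_2,\cF_3$ of $X$ such that $\cF_\lambda$ is defined by $d\theta_\lambda$ near $H_\lambda$.
\end{proposition}

\begin{proof}
Let $h'_\lambda$ be the function given by Lemma~\ref{lem:walls} for the wall $H_\lambda$ of $Z_{\lambda-1}$. Both $dh_\lambda$ and $dh'_\lambda$ annihilate the complex tangent lines of $H_\lambda$. So $dh_\lambda\wedge dh'_\lambda$ vanishes on $H_\lambda$, and hence near $H_\lambda$. The two forms therefore define a single foliation near $Z_{\lambda-1}\cup Z_\lambda$. In particular it is defined on $X\setminus K$, where $K$ is $Z_{\lambda+1}$ with a thin collar removed.

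Let $\Omega$ be a connected Stein neighborhood of $Z_{\lambda+1}$. Then $\Omega\setminus K$ is connected, because $\partial K$ is. Choose holomorphic functions $x,y$ on $\Omega$ with $dx\wedge dy\not\equiv0$. After exchanging them if necessary, the foliation is defined on $\Omega\setminus K$ by $dx-s\,dy$ for a meromorphic function $s$. Extending $s$ to $\Omega$ extends the foliation to $X$. The three foliations are distinct by Lemma~\ref{lem:core}.
\end{proof}

\section{Stein trisections force projectivity}
\label{sec:projective}

We will use the following results of Kodaira; see~\cite[Sections~IV.2, IV.6 and~VI.5]{BHPV}.

\begin{theorem}
\label{thm:kodaira}
Let $X$ be a compact complex surface.
\begin{enumerate}
\item If $X$ has a holomorphic line bundle $L$ with $c_1(L)^2>0$, then $X$ is projective.
\item If $X$ is not projective but has a non-constant meromorphic function, then there is a holomorphic map $p\colon X\to\Gamma$ onto a smooth curve, with elliptic general fiber. Every meromorphic function on $X$ is pulled back from $\Gamma$, and every irreducible compact curve in $X$ lies in a fiber.
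\item If $b_1(X)$ is even, then $b^+(X)=2\dim H^2(X,\cO)+1$.
\end{enumerate}
\end{theorem}

The foliations $\cF_\lambda$ form a $3$--web, and we recall its Blaschke curvature (see~\cite{PP}). Locally, choose meromorphic forms $\omega_\lambda$ defining the $\cF_\lambda$ with $\omega_1+\omega_2+\omega_3=0$. They are unique up to a common factor. There is a unique meromorphic $1$--form $\psi$ with $d\omega_\lambda=\psi\wedge\omega_\lambda$ for all $\lambda$. Multiplying the $\omega_\lambda$ by $k$ adds $dk/k$ to $\psi$. So $\kappa=d\psi$ is a globally defined meromorphic $2$--form on $X$.

Near a point of $\Sigma^*$, the functions $(\theta_1,\theta_2)$ are holomorphic coordinates in which $\Sigma=\R^2$, and $\theta_3$ is real on $\R^2$. There, the web is the complexification of the non-singular real web on $\Sigma^*$ defined by the $d\theta_\lambda$, and the forms above can be chosen with real coefficients.

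The two cases $\kappa\equiv0$ and $\kappa\not\equiv0$ need different arguments.

\begin{proposition}
\label{prop:flat}
If $\kappa\equiv0$, then $X$ is projective.
\end{proposition}

\begin{proof}
We construct holomorphic functions $t_\lambda$ near $H_\lambda$ with $t_1t_2t_3=1$, and we use them as the transition functions of a line bundle.

Let $S$ be the universal cover of $\Sigma^*$, and fix branches $\theta_\lambda\colon S\to\R$. For $\sigma\in\pi_1(\Sigma^*)$ we have $\theta_\lambda\circ\sigma=\theta_\lambda+a_\lambda(\sigma)$, where $a_\lambda$ is a homomorphism to $2\pi\Z$. By Lemma~\ref{lem:core}, the $a_\lambda$ are pairwise linearly independent. In particular $\theta_\lambda(S)=\R$.

Since $\psi$ is closed, the real forms $\omega_\lambda$ on $S$ can be rescaled to be closed, and the rescaling is unique up to a constant. So there are real-analytic functions $x_\lambda$ on $S$ with $x_1+x_2+x_3=0$ such that $dx_\lambda$ is a nowhere vanishing multiple of $d\theta_\lambda$. By uniqueness,
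$$x_\lambda\circ\sigma=c(\sigma)\,x_\lambda+b_\lambda(\sigma),\qquad b_1+b_2+b_3=0,$$
where $c$ is a homomorphism to $\R^*$ that does not depend on $\lambda$.

Near each point of $S$, we can write $x_\lambda$ as a real-analytic germ composed with $\theta_\lambda$. A real-analytic germ on $\R$ has a unique maximal extension to an interval, and this extension is locally constant as a function of the point of $S$. Hence $x_\lambda=\eta_\lambda\circ\theta_\lambda$ on all of $S$, for a real-analytic function $\eta_\lambda\colon\R\to\R$ whose derivative does not vanish. It follows that $c>0$, and that $c(\sigma)=1$ and $b_\lambda(\sigma)=0$ whenever $a_\lambda(\sigma)=0$.

Thus $\log c$ is a real multiple of both $a_1$ and $a_2$, so $c\equiv1$. Then $b_\lambda$ is a homomorphism, and $b_\lambda=n_\lambda a_\lambda$ for a real number $n_\lambda$, which is nonzero because $\eta_\lambda$ is injective. The solutions of $\sum n_\lambda a_\lambda=0$ form a line in $\R^3$ that is defined over $\mathbb Q$. After multiplying the $x_\lambda$ by a common constant, we may therefore assume that $n_\lambda\in\Z$.

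Let $P_\lambda$ be the image of $a_\lambda$. The function $e^{i\eta_\lambda}$ descends to $\R/P_\lambda$ and extends holomorphically to a neighborhood of this circle in $\C/P_\lambda$. Since $\pi_1(\Sigma^*)\to\pi_1(H_\lambda)$ is onto, our branch of $\theta_\lambda$ extends to a holomorphic map from a neighborhood of $H_\lambda$ to $\C/P_\lambda$. So
$$t_\lambda=e^{i\eta_\lambda(\theta_\lambda)}$$
is a single-valued holomorphic submersion near $H_\lambda$, with $|t_\lambda|=1$ on $H_\lambda$. The identity $t_1t_2t_3=1$ holds on the totally real surface $\Sigma^*$, and hence near $\Sigma$.

At a point of $\Sigma$, the covectors $d\log|t_\lambda|$ are nonzero multiples of the covectors $d(s_{\lambda-1}-s_\lambda)$ from \eqref{eq:model}. Both triples sum to zero, so the three multipliers are equal. After inverting all the $t_\lambda$ if necessary, near $H_\lambda$ we have
$$|t_\lambda|<1\ \text{ on } Z_\lambda\setminus H_\lambda,\qquad |t_\lambda|>1\ \text{ on } Z_{\lambda-1}\setminus H_\lambda.$$

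Choose thin open neighborhoods $O_\lambda$ of the $Z_\lambda$. Let $L$ be the holomorphic line bundle with frames $e_\lambda$ over $O_\lambda$ related by $e_{\lambda-1}=t_\lambda e_\lambda$. Given any local frame $e$, put $\phi_\lambda=\log|e_\lambda/e|$. These functions are pluriharmonic. Among those defined at a given point, $\phi_\lambda$ is maximal exactly when the point lies in $Z_\lambda$. After shrinking the $O_\lambda$, there is an $\eps>0$ such that $\phi_\lambda<\max_\mu\phi_\mu-2\eps$ near $\partial O_\lambda$.

We now use the regularized maximum $M_\eps$ of~\cite[Lemma~I.5.18]{Demailly}. It is smooth, convex and within $\eps$ of the maximum. It commutes with adding a constant to all arguments, and it ignores any argument that is at least $2\eps$ below the largest. Let $\phi$ be $M_\eps$ applied to those $\phi_\lambda$ that are defined. Then $\|e\|=\exp(-\phi)$ defines a smooth Hermitian metric on $L$. Its curvature is semipositive, since $\phi$ is plurisubharmonic.

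Near a point of $\Sigma^*$, the functions $(\log t_1,\log t_2)$ are holomorphic coordinates. In the frame $e_1$ we have $\phi=\chi(\log|t_1|,\log|t_2|)$, where $\chi(s,s')=M_\eps(0,-s',s)$. The convex function $\chi$ is at bounded distance from $\max(0,-s',s)$, so the image of its gradient contains an open triangle. By Sard's theorem, its Hessian is positive definite somewhere. At such a point no argument is ignored, so $|s|,|s'|\le2\eps$. For small $\eps$, the curvature of $L$ is therefore positive at some point of the coordinate chart. Hence $c_1(L)^2>0$, and $X$ is projective by Theorem~\ref{thm:kodaira}(1).
\end{proof}

\begin{lemma}
\label{lem:invariant}
If $\kappa\not\equiv0$, then $X$ has a non-constant meromorphic function that is real on a non-empty open subset of $\Sigma$.
\end{lemma}

\begin{proof}
Write $\kappa=k\,\omega_1\wedge\omega_2$. The forms $\hat\omega_\lambda=\sqrt k\,\omega_\lambda$ are independent of all choices up to a common sign. The corresponding form $\hat\psi=\psi+dk/2k$ is meromorphic. If we write $\hat\psi=\nu_1\hat\omega_1+\nu_2\hat\omega_2$, then $\nu_1^2$ and $\nu_2^2$ are meromorphic functions on $X$. They are real on $\Sigma^*$, wherever they are defined, because the web is real there. If both were constant, we would have
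$$\kappa=d\hat\psi=\nu_1\,d\hat\omega_1+\nu_2\,d\hat\omega_2=\hat\psi\wedge\hat\psi=0.$$
So one of them is non-constant.
\end{proof}

\begin{proposition}
\label{prop:curved}
If $\kappa\not\equiv0$, then $X$ is projective.
\end{proposition}

\begin{proof}
Suppose not. We will show that $\Sigma=\Sigma^*$ and derive a contradiction.

Let $I$ be the function of Lemma~\ref{lem:invariant}, and let $p\colon X\to\Gamma$ be as in Theorem~\ref{thm:kodaira}(2). Then $I$ is a holomorphic map $X\to\CP^1$ that factors through $p$. By analytic continuation, it sends all of $\Sigma$ to the circle $\R\cup\{\infty\}$. So $p|_\Sigma$ has real rank at most one. On the other hand, $I|_\Sigma$ is not constant, since $\Sigma^*$ is totally real.

At least two of the foliations, say $\cF_1$ and $\cF_2$, differ from the fibration. Every proper analytic subset of $X$ lies in finitely many fibers. So all but finitely many fibers are smooth elliptic curves along which $\cF_1$ and $\cF_2$ are non-singular and transverse to the fiber. Let $\ell$ be a component of a generic non-empty level set of $I|_\Sigma$. It is a circle contained in such a fiber $E$.

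The leaves of $\cF_1$ identify a neighborhood of $E$ with $\Delta\times E$, where $\Delta\subset\Gamma$ is a disk with coordinate $v$. Let $z$ be a flat coordinate on $E$. Holomorphic functions on $E$ are constant, so the slope $dz/dv$ of $\cF_2$ depends only on $v$. Hence $\cF_1$ and $\cF_2$ have the multivalued first integrals
$$x_1=z,\qquad x_2=z-\Psi(v)$$
for some holomorphic function $\Psi$ on $\Delta$.

Pass to the universal cover of a tubular neighborhood of $\Sigma$. Let $\widetilde\Sigma$ be the preimage of $\Sigma$, and let $\tilde\ell$ be a component of the preimage of $\ell$. For $\lambda=1,2$, the form $d\theta_\lambda$ does not vanish on the circle $\ell$, because $\cF_\lambda$ is transverse to $E$. So $\theta_\lambda$ maps $\tilde\ell$ diffeomorphically onto $\R$. Near $\tilde\ell$ we can therefore write $x_\lambda=\eta_\lambda(\theta_\lambda)$, where $\eta_\lambda\colon\R\to\C$ is a real-analytic immersion.

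The function $\eta_1(\theta_1)-\eta_2(\theta_2)=\Psi(v)$ has real rank at most one on $\widetilde\Sigma$. Since $(\theta_1,\theta_2)$ are coordinates on $\Sigma^*$, the ratio $\eta_1'(\theta_1)/\eta_2'(\theta_2)$ is real on an open subset of $\R^2$, and hence on all of $\R^2$. After multiplying $x_1$ and $x_2$ by a common constant and adding constants to them, we may assume that $\eta_1$ and $\eta_2$ are real-valued. The formula $x_\lambda=\eta_\lambda(\theta_\lambda)$ now extends $x_1$ and $x_2$ holomorphically to a connected neighborhood of the whole of $\widetilde\Sigma$. If this neighborhood is thin enough, then on it
\begin{equation}
\label{eq:sym}
\widetilde\Sigma=\{\im x_1=\im x_2=0\}\qquad\text{and}\qquad d(x_1-x_2)\wedge dp=0.
\end{equation}
The first identity holds because $\eta_\lambda'$ is real and nonzero. The second holds near $\tilde\ell$, and hence everywhere.

Suppose that $q\in\Sigma\setminus\Sigma^*$, and work near a lift of $q$. By Lemma~\ref{lem:core}, a branch $\Lambda$ of the curve $\{d\theta_1\wedge d\theta_2=0\}$ passes through $q$. It is part of the tangency locus of $\cF_1$ and $\cF_2$, which is a proper analytic subset of $X$. So $\Lambda$ lies in a fiber of $p$. Near a general point of $\Lambda$ there are coordinates in which $\Lambda=\{y=0\}$ and $p=y^e$. By \eqref{eq:sym}, $x_1-x_2$ is therefore constant on $\Lambda$, and the constant is real since $q\in\Sigma$. Again by \eqref{eq:sym}, the set $\Lambda\cap\{\im x_1=0\}$ lies in $\Sigma$. It is infinite, because a harmonic function has no isolated zeros. But it lies in $\Sigma\setminus\Sigma^*$, which is finite by Lemma~\ref{lem:core}. This shows that $\Sigma=\Sigma^*$.

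Now $d\theta_1$ vanishes nowhere on $\Sigma$, so $\Sigma$ is a torus. The image of $H^1(H_\lambda;\R)$ in $H^1(\Sigma;\R)$ is then the line spanned by $[d\theta_\lambda]$. These three lines are distinct, so $k_\lambda=b_1(\partial Z_\lambda)=0$ by the Mayer--Vietoris sequence. Thus $X$ is simply connected with $\chi(X)=3$, and $b_2(X)=1$. By Theorem~\ref{thm:kodaira}(3), $b^+(X)=1$ and $H^2(X,\cO)=0$. So a generator of $H^2(X;\Z)$ has positive square and is the Chern class of a holomorphic line bundle. By Theorem~\ref{thm:kodaira}(1), $X$ is projective, contrary to our assumption.
\end{proof}

The two halves of the main theorem are now in place.

\begin{mainagain}
A compact complex surface admits a Stein trisection if and only if it is projective.
\end{mainagain}

\begin{proof}
If $X$ is projective, a generic linear projection gives a finite holomorphic map $X\to\CP^2$, and Theorem~\ref{thm:exist} provides a Stein trisection. Conversely, a Stein trisection determines a web by Proposition~\ref{prop:foliations}. Whether or not its curvature vanishes, $X$ is projective, by Propositions~\ref{prop:flat} and~\ref{prop:curved}.
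\end{proof}

\section{Examples}
\label{sec:examples}

We first compute the parameters of the trisections constructed above. We then show that the topological conditions in the definition of a trisection cannot be dropped from the converse.

\subsection{Parameters of the pullback trisections}

Let $f\colon X\to\CP^2$ be finite, let $L=f^*\cO(1)$, and let $C$ and $m$ be as in Section~\ref{sec:bridge}. The ramification divisor has class $K_X+3L$, so the total ramification over a general line is $(K_X+3L)\cdot L$. By the proof of Proposition~\ref{prop:bridge}, $C$ meets the core torus in $2m$ groups of points, each with one point on every sheet. The same proof identifies the first two sectors of $X$ with the product of $D^2$ and a branched cover of a disk in a general line, the disk containing all the branch points. The Riemann--Hurwitz formula gives
$$g=1+m\,(K_X+3L)\cdot L,\qquad k_1=k_2=1+(K_X+2L)\cdot L,$$
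and $k_3=2+g-2k_1-\chi(X)$.

For instance, let $X\subset\CP^3$ be the $b$--fold cyclic cover branched along a smooth plane curve of degree $b\ge2$. A general pencil has $m=b(b-1)$ tangent lines, so $g=1+b^2(b-1)^2$ and $k_1=k_2=(b-1)^2$. The quadric gets a Stein trisection with $(g;k_1,k_2,k_3)=(5;1,1,1)$, and every cyclic quartic gets one with parameters $(145;9,9,105)$.

\subsection{A non-projective torus made of three analytic polyhedra}

Color the hexagonal tiling of the plane with three colors so that adjacent tiles have different colors. Choose affine coordinates in which the color-preserving translations form the lattice $\Z^2$. The edges then have rational directions, and $\R^2/\Z^2$ is tiled by three embedded convex hexagons.

For a real $2\times2$ matrix $M$, consider the torus
$$X=\C^2/\bigl(\Z^2+(M+i\,\mathrm{Id})\Z^2\bigr)$$
and the map $\im\colon X\to\R^2/\Z^2$. The preimage of a slightly enlarged open hexagon is a logarithmically convex Reinhardt domain in $(\C^*)^2$, so it is Stein. Inside it, the preimage of the hexagon itself is defined by monomial inequalities. Thus $X$ is a union of three analytic polyhedra with disjoint interiors, and they satisfy \eqref{eq:model}.

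Up to sign, the real parts of the six periods of $dz_1\wedge dz_2$ are $1$, the four entries of $M$, and $\det M-1$. If the entries of $M$ are algebraically independent, these numbers are linearly independent over $\mathbb Q$. Then $X$ has no nonzero integral class of type $(1,1)$, so it is not projective. This is consistent with Theorem~\ref{thm:main}, because the decomposition is not a trisection: its sectors are copies of $T^2\times D^2$, its walls are disconnected, and its core consists of six tori.

\end{document}
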